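# Universality of zero distributions under repeated differentiation and the heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the zeros of polynomials $P_n$ of degree $n$ have limiting distribution $\mu$ in $\mathbb C$. We determine the limiting zero distribution of the derivatives of order $tn+o(n)$, $0\le t<1$, and of the heat evolution of $P_n$ at any complex time. Its potential is given by a minimax formula. The formula holds for every sequence $P_n$ when $\mu$ has no rectifiable part, and almost surely for independent zeros with an arbitrary law $\mu$. Consequences include the Hall–Ho heat flow conjecture for polynomials, their GUE-to-circular-law conjecture, and the zero distribution of high-order derivatives of iterated polynomials.

## 1. Introduction

Write $\mu[P]$ for the normalized zero counting measure of a polynomial $P$. Throughout, $\deg P_n=n$, where $n$ runs through an infinite set of integers, and $\mu[P_n]$ converges weakly to a probability measure $\mu$ on $\mathbb C$. We consider two operations:

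- **(D)** $Q_n=P_n^{(k_n)}/k_n!$, where $k_n/n\to t\in[0,1)$;
- **(H)** $Q_n=\exp\left(-\frac{\tau}{2n}\frac{d^2}{dz^2}\right)P_n$, where $\tau\in\mathbb C\setminus\{0\}$.

Does $\mu[Q_n]$ converge, is the limit determined by $\mu$, and what is it? The example $z^n-1$ shows that some hypothesis is needed.

### Previous results

*Derivatives of fixed order.* Totik [To] and Henriksen, Petersen and Uhre [HPU] proved $\mu[Q_n]\to\mu$ under conditions on $\mu$ and the components of the complement of its support. The paper [HPU], motivated by iterated polynomials, also assumes that the zeros "center" on a compact set.

*Independent zeros.* Here $\mu[Q_n]\to\mu$ for every $\mu$ when $k_n=1$ (Kabluchko [Ka]) and when $k_n=o(n)$ (Zhu [Zh], after [ANP]). For $t>0$ and rotationally invariant $\mu$, O'Rourke [OR] and Jalowy [Ja] proved the conjecture of [OS, HK] under logarithmic moment conditions. Jalowy also treats some non-radial laws under a uniqueness hypothesis, and (H) for small times when the Cauchy transform of $\mu$ is Lipschitz.

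*Special families.* For $t>0$ and for (H), limits are also known for:

- real zeros, under flows that keep them real (see [HK] and the references in [Ja]);
- independent coefficients [FY, HHJK];
- zeros equally spaced on concentric circles [NV, HP];
- powers of a fixed polynomial, by saddle point analysis [BHS, HS, HJK];
- several Gaussian matrix models under (H), including Ginibre to semicircle (Assiotis [As]).

Hall and Ho [HH] conjectured that under a regularity assumption on $\mu$ the small-time limit in (H) depends only on $\mu$. Universality is left open in [Ja] and [As]. For (D) with $t>0$, even the existence of a limit for independent zeros with a general law was, to our knowledge, open.

### Results

Put $\langle x\rangle=(1+|x|^2)^{1/2}$. Normalize $P_n$ and define the potential of $\mu$ by
$$P_n(w)=\prod_{j=1}^n\frac{w-x_j}{\langle x_j\rangle},\qquad u(w)=\int\log\frac{|w-x|}{\langle x\rangle}\,d\mu(x).$$
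For $z\in\mathbb C$ define a phase $\Phi_z$ and a class of piecewise $C^1$ *admissible contours* as follows.

- In case (D), $\Phi_z(w)=u(w)-t\log|w-z|$. The admissible contours are the closed curves in $\mathbb C\setminus\{z\}$ with nonzero winding number about $z$.
- In case (H), $\Phi_z(w)=u(w)+\operatorname{Re}\frac{(w-z)^2}{2\tau}$. The admissible contours are the paths $\gamma:\mathbb R\to\mathbb C$ with $\gamma(s)=c+se^{i\theta}$ for all large $|s|$, where $\operatorname{Re}(e^{2i\theta}/\tau)<0$.

In both cases set
$$\boxed{\,U(z)=\inf_{\gamma\ \mathrm{admissible}}\ \sup_{w\in\gamma}\Phi_z(w).\,}$$

**Proposition 1.** *For every $\mu$, the function $U$ is subharmonic. The measure $\frac1{2\pi}\Delta U$ has mass $1-t$ in case (D) and mass $1$ in case (H).*

Let $\mu_t$ in case (D), and $\mu^\tau$ in case (H), be this measure normalized to have mass one. If $t=0$, the maximum principle and upper semicontinuity give $U=u$, so $\mu_0=\mu$.

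Call a measure *rectifiable* if it is absolutely continuous with respect to length $\mathcal H^1$ on a countable union of rectifiable curves. Say that $\mu$ *has no rectifiable part* if it dominates no nonzero rectifiable measure. Examples are all measures with a planar density and all measures carried by a set of zero length.

**Theorem A (universality).** *Suppose $\mu$ has no rectifiable part. For every sequence with $\mu[P_n]\to\mu$,*
$$\tfrac1n\log|Q_n|\to U\quad\text{in }L^1_{\rm loc}(\mathbb C).\tag{1}$$
*Consequently $\mu[Q_n]$ converges weakly to $\mu_t$ in case (D) and to $\mu^\tau$ in case (H).*

For compactly supported rotationally invariant $\mu$, the hypothesis is also necessary for the conclusion to hold at all $t$ (Section 6.4). For random zeros it can be dropped.

**Theorem B (random zeros).** *Let the zeros of $P_n$ be i.i.d. with an arbitrary law $\mu$. Then the conclusions of Theorem A hold almost surely.*

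*More generally, they hold almost surely if $\mu[P_n]\to\mu$ almost surely and the labelled zeros satisfy*
$$\operatorname{Law}(x_1,\dots,x_n)\le e^{C_0n}\rho_n^{\otimes n},\tag{2}$$
*where $C_0$ is a constant and the $\rho_n$ are probability measures dominated by one locally finite measure $\rho$.*

In case (D) write $U=U_t$. It solves the Hamilton–Jacobi equation suggested by the identity $P^{(k+1)}=P^{(k)}(\log P^{(k)})'$.

**Theorem C.** *If $\mu$ has compact support and $0<t_1<t_2<1$, then*
$$U_{t_2}-U_{t_1}=\int_{t_1}^{t_2}\log\frac{|\nabla U_t|}{t}\,dt\quad\text{in }L^1_{\rm loc}(\mathbb C).$$

Let $\mathcal C(w)=\int(w-x)^{-1}d\mu(x)$. For $|\tau|\le1$, let $\mathcal E_\tau$ be the image of the uniform law on the unit disc under $a\mapsto a+\tau\bar a$. Thus $\mathcal E_0$ is the circular law and $\mathcal E_1$ is the semicircle law. The following statements prove conjectures of Hall and Ho [HH].

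**Corollary D.**

1. *If $\mathcal C$ is $L$-Lipschitz and $|\tau|L\le1$, then in case (H), for every sequence with $\mu[P_n]\to\mu$, we have $\mu[Q_n]\to(\mathrm{id}+\tau\mathcal C)_\#\mu$.*
2. *If $\mu=\mathcal E_0$ and $|\tau|\le1$, this limit is $\mathcal E_\tau$. By the circular law [TV], this applies almost surely to characteristic polynomials of $n^{-1/2}(a_{ij})_{i,j\le n}$, for any i.i.d. entries with mean $0$ and variance $1$.*
3. *Let $P_n$ be the characteristic polynomial of a GUE matrix, scaled to have limit $\mathcal E_1$, and let $|\tau|<1$. The zero distribution of $\exp\left(\frac{1-\tau}{2n}\frac{d^2}{dz^2}\right)P_n$ converges almost surely to $\mathcal E_\tau$.*

For the iterates that motivated [HPU], we can let the order of the derivative grow with the degree.

**Corollary E.** *Let $q$ be a polynomial of degree $d\ge2$, not affinely conjugate to $z^d$ or to $\pm$ a Chebyshev polynomial. Let $\omega$ be the equilibrium measure of its Julia set. If $k_j/d^j\to t\in[0,1)$, then $\mu[(q^{\circ j})^{(k_j)}]\to\omega_t$. In particular the limit is $\omega$ whenever $k_j=o(d^j)$.*

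### Method

A contour integral for $Q_n$ gives the upper bound in (1). The difficulty is to exclude cancellation in this integral, knowing only the distribution of the zeros.

If $Q_n$ is too small near a point, we split the integrand into two holomorphic pieces, as one splits a power series at an Ostrowski gap. Let $v_+$ and $v_-$ be their exponential growth rates. If $\min(v_+,v_-)$ is subharmonic, Liouville's theorem produces a contour better than the optimal one, which is impossible. Two theorems on harmonic measure show that this minimum can fail to be subharmonic only on the rectifiable part of $\mu$. For random zeros we exclude failure there too.

The use of lower envelopes of subharmonic limits follows Eremenko and Sodin's approach to value distribution; see [EFS]. Section 5 divides $P_n$ by single linear factors, a device used differently in [Ja].

## 2. Preliminaries and the upper bound

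We allow a subharmonic function to be identically $-\infty$. For holomorphic functions $F_n$ on a domain, write $F_n\rightsquigarrow v$ if $\frac1n\log|F_n|$ tends to the subharmonic function $v$ in $L^1_{\rm loc}$, or locally uniformly when $v\equiv-\infty$. We use these standard facts [Hö, §3.2], [Ra]:

- If $\frac1n\log|F_n|$ is locally uniformly bounded above, then $F_n\rightsquigarrow v$ along a subsequence.
- If $F_n\rightsquigarrow v$ and $K$ is compact, then $\limsup\frac1n\log\max_K|F_n|\le\max_Kv$ (Hartogs' lemma).
- A subharmonic function is at each point the limit of its averages over small discs. Hence an a.e. inequality between subharmonic functions holds everywhere. Also, a difference of locally bounded subharmonic functions is subharmonic if its Laplacian is nonnegative.

For a test function $\varphi$, the function $x\mapsto\int\varphi(w)\log(|w-x|/\langle x\rangle)\,dA(w)$ is bounded and continuous. Since $|P_n(w)|\le\langle w\rangle^n$, it follows that $P_n\rightsquigarrow u$. Note that $\Delta u=2\pi\mu$.

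In case (H) fix $\alpha$ with $\alpha^2=-\tau$. Then $Q_n(z)=\mathbb E\,P_n(z+\alpha N/\sqrt n)$, with $N$ a standard real Gaussian. By Cauchy's theorem, every admissible $\gamma$ satisfies, in the two cases respectively,
$$Q_n(z)=\frac1{2\pi i\operatorname{Ind}_\gamma(z)}\int_\gamma\frac{P_n(w)\,dw}{(w-z)^{k_n+1}},\qquad Q_n(z)=\pm\frac{\sqrt n}{\alpha\sqrt{2\pi}}\int_\gamma P_n(w)e^{\frac{n(w-z)^2}{2\tau}}dw.\tag{3}$$
Using $\langle z+h\rangle\le\langle z\rangle e^{|h|}$, we get in both cases
$$|Q_n(z)|\le(C\langle z\rangle)^n.\tag{4}$$

**Lemma 2.** *If $Q_n\rightsquigarrow V$ along a subsequence, then $V\le U$.*

*Proof.* Let $\gamma$ be admissible for $z_0$. It is admissible for all $z$ near $z_0$, and $\sup_\gamma\Phi_z$ is continuous in $z$ there. Formula (3) and Hartogs' lemma give $\limsup\frac1n\log|Q_n(z)|\le\sup_\gamma\Phi_z$. In case (H) the tails of $\gamma$ are negligible because $|P_n(w)|\le\langle w\rangle^n$. So $V(z)\le\sup_\gamma\Phi_z$ for a.e. $z$ near $z_0$, and hence at $z_0$. ∎

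**Lemma 3.** *There is a line $s\mapsto o+se^{i\theta}$ such that, for every $\varepsilon>0$,*
$$u(o+se^{i\theta})\ge(1-\varepsilon)\log(1+|s|)-C_\varepsilon\qquad(s\in\mathbb R),\tag{5}$$
*and such that $\liminf_{s\to+\infty}U(o+se^{i\theta})/\log s$ is at least $1-t$ in case (D) and at least $1$ in case (H).*

*Proof.* Choose $o$ with $u(o)>-\infty$. For $w=o+se^{i\theta}$ we have
$$|w-x|\ge\max(|s|,|x-o|)\,|\sin(\theta-\arg(x-o))|.$$
Therefore
$$u(w)-u(o)\ge\int\log^+\frac{|s|}{|x-o|}\,d\mu(x)+\int\log|\sin(\theta-\arg(x-o))|\,d\mu(x).$$
The last integral is finite for a.e. $\theta$, by Fubini. The first is at least $\mu(\{|x-o|\le R\})\log^+(|s|/R)$ for every $R$. This proves (5) for a.e. $\theta$.

Let $z=o+s_0e^{i\theta}$ with $s_0\ge1$. In case (D), every admissible contour meets the ray $s>s_0$. On this ray $\Phi_z\ge(1-\varepsilon-t)\log s_0-C_\varepsilon$ for small $\varepsilon$.

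In case (H), choose $\theta$ with $c=\operatorname{Re}(e^{2i\theta}/2\tau)>0$. Every admissible contour meets the line, and on it
$$\Phi_z\ge(1-\varepsilon)\log(1+|s|)+c(s-s_0)^2-C_\varepsilon\ge(1-\varepsilon)\log s_0-C'_\varepsilon.\qquad∎$$

## 3. The minimum of two subharmonic functions

The symbol $\wedge$ denotes the infimum of measures. Let $\omega_1,\omega_2,\omega_3$ be harmonic measures of pairwise disjoint bounded plane domains. We use two published theorems, neither of which assumes any boundary regularity.

**(H2)** (Bishop [Bi]; see also [AMTV, §1].) If $\omega_1$ and $\omega_2$ are mutually absolutely continuous on a Borel set $E$, then $E$ has a countably rectifiable subset, of full harmonic measure in $E$, on which both are equivalent to $\mathcal H^1$. In particular, $\omega_1\wedge\omega_2$ is rectifiable.

**(H3)** (Eremenko, Fuglede and Sodin [EFS].) The three measures are carried by Borel sets with empty common intersection. Thus $\omega_1\wedge\omega_2\wedge\omega_3=0$.

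**Lemma 4.** *Let $g_1,g_2,g_3\ge0$ be differences of locally bounded subharmonic functions on a domain, with $g_ig_j=0$ for $i\ne j$. Then $|\Delta g_1|\wedge|\Delta g_2|$ is rectifiable, and $|\Delta g_1|\wedge|\Delta g_2|\wedge|\Delta g_3|=0$.*

*Proof.* The statement is local. After multiplying by a smooth cutoff, we may assume that the $g_i$ have compact support in a disc $B$ with Green function $G$. Put $\nu_i=-\frac1{2\pi}\Delta g_i$.

The potential $G|\nu_i|$ is bounded. Indeed, Riesz measures of bounded subharmonic functions have bounded Green potentials, and the cutoff adds only terms in $L^{3/2}$. Thus $g_i=G\nu_i$ everywhere, and $|\nu_i|$ charges no polar set.

The sets $\Omega_i=\{g_i>0\}$ need not be open. We handle this with classical facts about Brownian motion [Do].

*Step 1: domination by exit distributions.* Let $W$ be Brownian motion killed on leaving $B$, and let $T_i=\inf\{s>0:W_s\notin\Omega_i\}$. Each $g_j$ is almost surely continuous along the path, so $g_i(W_{T_i})=0$. If the path starts in $\Omega_i$, then $T_i>0$, and continuity gives $g_j(W_{T_i})=0$ for every $j$.

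Hunt's identity states that $\mathbb E_xG(W_{T_i},y)=\mathbb E_yG(x,W_{T_i})$. It shows that the signed measure $\int\mathbb P_x(W_{T_i}\in\cdot)\,d\nu_i(x)$ has Green potential $y\mapsto\mathbb E_yg_i(W_{T_i})=0$. So this measure vanishes. For $x\notin\Omega_i$ outside a polar set, $T_i=0$ almost surely. Hence
$$\nu_i|_{B\setminus\Omega_i}=-\int_{\Omega_i}\mathbb P_x(W_{T_i}\in\cdot)\,d\nu_i(x).$$
Put $\eta_i=\int_{\Omega_i}\mathbb P_x(W_{T_i}\in\cdot)\,d|\nu_i|(x)$. Then $|\nu_i|\le\eta_i$ off $\Omega_i$, and $\eta_i$ charges none of the sets $\Omega_j$. Consequently
$$|\nu_1|\wedge|\nu_2|\le\eta_1\wedge\eta_2,\qquad|\nu_1|\wedge|\nu_2|\wedge|\nu_3|\le\eta_1\wedge\eta_2\wedge\eta_3.\tag{6}$$

*Step 2: passage to open sets.* Let $\varepsilon>0$. By Cartan's quasicontinuity theorem, there is an open set $O\Subset B$ of arbitrarily small Green capacity such that the restrictions of the $g_i$ to $F=\mathbb C\setminus O$ are continuous. The probability of hitting $O$ is the equilibrium potential of $O$, so we can arrange
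$$\int\mathbb P_x(W\text{ hits }O)\,d|\nu_i|(x)\le\|G|\nu_i|\|_\infty\operatorname{cap}(O)<\varepsilon.$$
The sets
$$\Omega_i'=\{x:\operatorname{dist}(x,F\cap\Omega_i)<\operatorname{dist}(x,F\setminus\Omega_i)\}$$
are pairwise disjoint open subsets of $B$, and $\Omega_i'\cap F=\Omega_i\cap F$. A path that starts in $\Omega_i$ and avoids $O$ therefore starts in $\Omega_i'$ and leaves both sets at the same time. Thus $\eta_i\le\eta_i'+e_i$, where $e_i$ has mass less than $\varepsilon$ and $\eta_i'$ is a mixture of harmonic measures of components of $\Omega_i'$.

There are countably many components, and harmonic measures of one component are mutually equivalent. By (H2) and (H3), $\eta_1'\wedge\eta_2'$ is rectifiable and $\eta_1'\wedge\eta_2'\wedge\eta_3'=0$.

By (6), $|\nu_1|\wedge|\nu_2|$ is dominated by a rectifiable measure plus a measure of mass at most $2\varepsilon$, and the triple infimum has mass at most $3\varepsilon$. Let $\varepsilon\to0$ along a sequence. ∎

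**Proposition 5.** *Let $a,b,c$ be subharmonic on a domain, with $c\not\equiv-\infty$, and suppose that each is at most the maximum of the other two. Then:*

1. *$\min(a,b)+c$ is subharmonic.*
2. *For $\lambda\in\mathbb R$, the function $m_\lambda=\max(\min(a,b),\lambda)$ is a difference of locally bounded subharmonic functions. The negative part $\sigma$ of $\Delta m_\lambda$ is rectifiable and satisfies $\sigma\le\Delta c$.*

*Proof.* First let $a,b,c$ be locally bounded. Put $M=\max(a,b)=\max(a,b,c)$. The functions $g_1=M-a$, $g_2=M-b$ and $g_3=M-c$ satisfy the hypotheses of Lemma 4.

Let $m=\min(a,b)=a+b-M$. Since $m+g_1=b$ and $m+g_2=a$, we have $(\Delta m)^-\le|\Delta g_1|\wedge|\Delta g_2|$. So $(\Delta m)^-$ is rectifiable.

The three functions $m+c+g_i$ equal $b+c$, $a+c$ and $a+b$, and so are subharmonic. Hence $(\Delta(m+c))^-\le|\Delta g_i|$ for $i=1,2,3$. By Lemma 4, $m+c$ is subharmonic.

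In general, apply this to $\max(a,\lambda)$, $\max(b,\lambda)$ and $\max(c,\lambda)$. This shows that $\sigma$ is rectifiable, and letting $\lambda\downarrow-\infty$ gives part 1. Finally, $m_\lambda+c=\max(\min(a,b)+c,\lambda+c)$ is subharmonic, so $\sigma\le\Delta c$. ∎

By the triangle inequality, the hypothesis on the maxima holds whenever $A_n\rightsquigarrow a$, $B_n\rightsquigarrow b$ and $A_n+B_n\rightsquigarrow c$.

## 4. Splitting the integrand

Fix $z\in\mathbb C$ and define the following objects.

- In case (D), let $X=\mathbb C\setminus\{z\}$, $k_n'=k_n+\lfloor\log n\rfloor$ and $\kappa_n(w)=(w-z)^{-k_n'-1}$. Let $\Gamma$ be a positively oriented circle about $z$. The shift by $\lfloor\log n\rfloor$ is needed only for (b) below.
- In case (H), let $X=\mathbb C$, $\kappa_n(w)=e^{n(w-z)^2/(2\tau)}$ and $\Gamma=z+\alpha\mathbb R$.

For a polynomial $R$ put $\ell_n(R)=\frac1{2\pi i}\int_\Gamma R\kappa_n\,dw$. Let $f_n=P_n\kappa_n$. On $X$ we have $f_n\rightsquigarrow\Phi_z$ and $\Delta\Phi_z=2\pi\mu$.

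**Lemma 6.** *There is a decomposition $f_n=f_n^++f_n^-$ into functions holomorphic on $X$, with $\frac1n\log|f_n^\pm|$ locally uniformly bounded above, such that:*

*(a) $f_n^+(x)=\ell_n\big(P_n(w)/(w-x)\big)$ for every zero $x\in X$ of $P_n$.*

*Suppose further that $Q_n\rightsquigarrow V$ and $f_n^\pm\rightsquigarrow v_\pm$ along a subsequence, and that $V(z)<\lambda$. Then:*

*(b) For each fixed $j\ge0$, $|\ell_n(w^jP_n)|\le e^{n\lambda}$ for all large $n$ in the subsequence.*

*(c) If $m_\lambda=\max(\min(v_+,v_-),\lambda)$ is subharmonic on $X$, then $U(z)\le\lambda$.*

*Proof.* By an affine change of variable, assume that $z=0$, and in case (H) that $\alpha=1$ and $\tau=-1$. Both $P_n$ and $Q_n$ still satisfy bounds of the form (4).

For (b) and (c), choose $\lambda_0\in(V(0),\lambda)$. By upper semicontinuity and Hartogs' lemma, there is $r\in(0,1)$ such that, for large $n$ in the subsequence,
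$$|Q_n(\zeta)|\le e^{n\lambda_0}\qquad(|\zeta|\le r).\tag{7}$$

**Case (D).** Write $P_n=\sum a_jw^j$, $k=k_n$ and $k'=k_n'$. Set
$$f_n^+=\sum_{j>k'}a_jw^{j-k'-1},\qquad f_n^-=\sum_{j\le k'}a_jw^{j-k'-1}.$$
Since $|a_j|\le C^n$, the local bounds hold. Moreover $v_+\le\log C$ for $0<|w|<1$, and $v_-\le\log C$ for $|w|>1$. Integration over a large circle gives $f_n^+(x)=\frac1{2\pi i}\oint\frac{f_n(w)}{w-x}dw$, which proves (a).

We have $Q_n(\zeta)=\sum_j\binom{k+j}{k}a_{k+j}\zeta^j$. So (7) and Cauchy's estimates give
$$|a_{k+j}|\le e^{n\lambda_0}r^{-j}\qquad(j\ge0).$$
As $\ell_n(w^jP_n)=a_{k'-j}$, this proves (b). It also shows that $v_+\le\lambda_0$ for $0<|w|<r/2$.

Assume that $m_\lambda$ is subharmonic. It is bounded above and equals $\lambda$ near $0$. By Liouville's theorem for subharmonic functions it is constant, so
$$\min(v_+,v_-)\le\lambda\quad\text{on }X.\tag{8}$$
On the line of Lemma 3, $\Phi_0\to+\infty$ while $v_-$ is bounded above near $\infty$. Since $\Phi_0\le\max(v_+,v_-)$, we get $v_+\to+\infty$ on this line. By (8), $v_-\le\lambda$ on a ray. The function $v_-$ extends subharmonically to $\infty$, and a ray is not thin at $\infty$ [Ra, Theorem 3.8.3]. Hence $v_-(\infty)\le\lambda$.

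Let $\lambda'>\lambda$. By upper semicontinuity, $F_1=\{v_-\ge\lambda'\}\cup\{0\}$ is compact and $F_2=\{v_+\ge\lambda'\}$ is closed in $\mathbb C$. They are disjoint by (8).

Take the union of those closed squares of a fine grid that meet $F_1$. Its boundary avoids $F_1\cup F_2$ and has total winding number $1$ about $0$. So one of the closed polygons forming this boundary is admissible, and $\Phi_0<\lambda'$ on it. This proves (c).

**Case (H).** By (3),
$$\int_{\mathbb R}f_n(x)e^{nx\zeta}dx=\sqrt{2\pi/n}\;e^{n\zeta^2/2}Q_n(\zeta).\tag{9}$$
Differentiating at $\zeta=0$, and using (7) with Cauchy's estimates on a small circle, gives (b).

Fourier inversion of (9) gives $f_n=f_n^++f_n^-$, where
$$f_n^\pm(w)=\sqrt{\frac n{2\pi}}\int_{\pm s>0}Q_n(-is)\,e^{-ns^2/2+insw}\,ds.$$
By (4), these functions are entire, and $\frac1n\log|f_n^\pm|$ is uniformly bounded above on each horizontal strip.

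For $\operatorname{Im}x>0$, Fubini's theorem gives $f_n^+(x)=\frac1{2\pi i}\int_{\mathbb R}\frac{f_n(w)}{w-x}dw$. By analytic continuation this holds for every $x$, with $\mathbb R$ replaced by a horizontal line below $x$. If $P_n(x)=0$, the integrand is entire and the line can be moved back. This proves (a).

By (4) and (7), there is $T>0$ such that $|Q_n(-is)|e^{-nT|s|/2}\le e^{n\lambda_0}$ for all real $s$. Hence $v_+\le\lambda_0$ on $\{\operatorname{Im}w\ge T\}$ and $v_-\le\lambda_0$ on $\{\operatorname{Im}w\le-T\}$. So $m_\lambda$ is bounded above and equals $\lambda$ outside a strip. If it is subharmonic, (8) follows again.

Let $\lambda'>\lambda$. The set $K=\{\Phi_0\ge\lambda'\}\cap\{|\operatorname{Im}w|\le T\}$ is compact. It is the disjoint union of the compact sets $K_\pm=K\cap\{v_\pm\ge\lambda'\}$. The sets
$$F_1=K_+\cup\{\operatorname{Im}w\le-T\},\qquad F_2=K_-\cup\{\operatorname{Im}w\ge T\}$$
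are at positive distance.

Again take the union of the squares of a fine grid that meet $F_1$. Its boundary avoids $F_1\cup F_2$, has even degree at every vertex, and agrees with a horizontal line outside a bounded set. It therefore contains a path joining the two ends of that line. This path is admissible, and $\Phi_0<\lambda'$ on it. ∎

**Proof of Theorem A and Proposition 1.** Suppose $\mu$ has no rectifiable part, and let $Q_n\rightsquigarrow V$ along a subsequence. Fix $z$ and $\lambda>V(z)$. Pass to a further subsequence along which $f_n^\pm\rightsquigarrow v_\pm$.

Apply Proposition 5 to $v_+,v_-,\Phi_z$ on $X$. The measure $(\Delta m_\lambda)^-$ is rectifiable and at most $2\pi\mu$, so it vanishes. Lemma 6(c) gives $U(z)\le\lambda$. Together with Lemma 2, this shows that $V=U$. Since $U\not\equiv-\infty$ by Lemma 3, compactness and (4) give (1).

In particular $U$ is subharmonic and $U\le\log\langle z\rangle+C$. Its Riesz mass is at most $\beta:=\lim(\deg Q_n)/n$.

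For arbitrary $\mu$, take radial mollifications $u^\varepsilon\downarrow u$. Up to additive constants, they are potentials of measures with smooth densities. On each admissible contour, the suprema of the corresponding phases decrease to $\sup_\gamma\Phi_z$, by upper semicontinuity and compactness. In case (H) only a compact part of the contour matters. Hence $U^\varepsilon\downarrow U$, and the three properties in the previous paragraph hold for every $\mu$.

For a subharmonic function of logarithmic growth, the Riesz mass equals $\lim_{r\to\infty}\max_{|z|=r}U(z)/\log r$. By Lemma 3 this is at least $\beta$, which proves Proposition 1.

Finally, (1) gives vague convergence of $\mu[Q_n]$ to a probability measure, and hence weak convergence. ∎

## 5. Random zeros

We keep the notation of Section 4. The next lemma is deterministic. It says that well-spread zeros of $P_n$ at which $f_n^+$ is small do not contribute to $(\Delta m_\lambda)^-$.

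**Lemma 7.** *Suppose $f_n^\pm\rightsquigarrow v_\pm$. Let $Y_n\subset X$ be uniformly bounded sets of distinct zeros of $P_n$, with $\frac1n\sum_{y\in Y_n}\delta_y\to\nu$. Assume that $|f_n^+|\le e^{n\lambda'}$ on $Y_n$ and that*
$$\sum_{y'\in Y_n\setminus\{y\}}|y-y'|^{-1/2}\le Kn\qquad(y\in Y_n).\tag{10}$$
*Then $(\Delta m_{\lambda''})^-\le2\pi(\mu-\nu)$ on $X$ for every $\lambda''>\lambda'$.*

*Proof.* Choose $\eta\in(0,K/e)$ with $2\eta\log(K/\eta)<\lambda''-\lambda'$. It suffices to work in a disc $B\Subset X$ of diameter at most $(\eta/K)^2<1$. By (10), $B$ contains at most $1+\eta n$ points of $Y_n$.

Let $S_n$ be the monic polynomial with these points as zeros. By (10) and the arithmetic–geometric mean inequality,
$$|S_n'(y)|^{-1/2}\le(K/\eta)^{\eta n}\qquad(y\in Y_n\cap B).$$
So the Lagrange polynomial $R_n$ interpolating $f_n^+$ on $Y_n\cap B$ satisfies $|R_n|\le e^{n\lambda''}$ on $B$ for large $n$.

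Since $f_n^-=-f_n^+$ on $Y_n$, the functions $h_n^\pm=(f_n^\pm\mp R_n)/S_n$ are holomorphic on $B$. Their sum is $f_n/S_n$.

Pass to a subsequence with $S_n\rightsquigarrow p$, where $\Delta p=2\pi\nu$ in $B$. The functions $\frac1n\log|S_n|$ are bounded in $L^1(B)$. By the sub-mean inequality, $\frac1n\log|h_n^\pm|$ is locally uniformly bounded above in $B$. We may therefore assume that $h_n^\pm\rightsquigarrow a_\pm$ and $f_n/S_n\rightsquigarrow c$, where $\Delta c=2\pi(\mu-\nu)$.

The bound on $R_n$ gives $\max(a_\pm+p,\lambda'')=\max(v_\pm,\lambda'')$. Hence
$$m_{\lambda''}+c=\max\big(\min(a_+,a_-)+c+p,\ \lambda''+c\big).$$
This is subharmonic by Proposition 5(1), which proves the lemma. ∎

**Proof of Theorem B.** The i.i.d. case is (2) with $\rho_n=\mu$. By (2) and Borel–Cantelli, events whose $\rho_n^{\otimes n}$-probability is $O(e^{-(C_0+1)n})$ almost surely occur only finitely often.

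For $M\in\mathbb N$, let $E_M$ be the compact set of points $x$ with $|x|\le M$ such that $\rho(\{|w-x|<r\})\le Mr$ for all $0<r\le1$. Outside $\bigcup_ME_M$, the upper linear density of $\rho$ is infinite. By [Ma, Theorem 6.9],
$$\mathcal H^1\Big(\mathbb C\setminus\bigcup_ME_M\Big)=0.\tag{11}$$
Fix $E=E_M$. Every disc of radius $r$ has $\rho|_E$-measure at most $Cr$. Consequently $\sup_y\int_E|x-y|^{-1/2}d\rho(x)\le C'$.

*Step 1: most zeros in $E$ are well spread.* Fix $\varepsilon>0$. Given an open set $O\supset E$ and a number $K_0$, call an index $i$ *bad* if either $x_i\in O\setminus E$, or
$$x_i\in E\quad\text{and}\quad\sum_{j<i}|x_i-x_j|^{-1/2}>K_0n.$$
Under $\rho_n^{\otimes n}$, given $x_1,\dots,x_{i-1}$, the index $i$ is bad with probability at most $\vartheta=\rho(O\setminus E)+C'/K_0$. So the probability of at least $\varepsilon n$ bad indices is at most $2^n\vartheta^{\varepsilon n}$. Choose $O$ and $K_0$ to make this at most $e^{-(C_0+1)n}$.

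The zeros in $E$ whose indices are not bad are distinct. The sum of $|y-y'|^{-1/2}$ over ordered pairs of them is at most $2K_0n^2$. Discard those for which the sum over $y'$ exceeds $2K_0n/\varepsilon$; there are at most $\varepsilon n$ of them.

Thus almost surely, for all large $n$, there is a set $Y_n\subset E$ of zeros that satisfies (10) with $K=2K_0/\varepsilon$ and omits at most $2\varepsilon n$ of the zeros in $O$, counted with multiplicity.

*Step 2: $f_n^+$ is large at only boundedly many of them.* Fix $z$ and $\lambda<\lambda'$. Put $\delta=\lambda'-\lambda$, and choose an integer $L$ with $L\delta/2>C_0+1$. Let $\mathcal B_n$ be the event that both of the following hold:

- $|\ell_n(w^jP_n)|\le e^{n\lambda}$ for $0\le j<L$;
- there are $L$ zeros $x\in E$, at mutual distances at least $n^{-3}$, with $|\ell_n(P_n/(w-x))|>e^{n\lambda'}$.

To bound the probability of $\mathcal B_n$, fix the indices of these $L$ zeros and the values of all other zeros. Let $R$ be the factor of $P_n$ formed by the other zeros, and put $\ell(F)=\ell_n(RF)$. Let $\mathcal A\subset E^L$ be the set of values $x=(x_1,\dots,x_L)$ of the chosen zeros for which both conditions hold. Write $S_x=\prod_i(w-x_i)$.

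For $x,y\in\mathcal A$, linearity gives
$$S_y(x_i)\,\ell\Big(\frac{S_x}{w-x_i}\Big)=\ell\Big(S_y\cdot\frac{S_x}{w-x_i}\Big)-\ell\Big(S_x\cdot\frac{S_y-S_y(x_i)}{w-x_i}\Big).$$
On the right, $S_y$ and $S_x$ are multiplied by polynomials of degree less than $L$ with bounded coefficients. By the first condition, applied to $y$ and to $x$, the right side is $O(e^{n\lambda})$. By the second condition, $|S_y(x_i)|=O(e^{-\delta n})$. The constants depend only on $M$ and $L$.

All but at most one of the $y_j$ are at distance at least $n^{-3}/2$ from $x_i$. Hence $\min_j|x_i-y_j|\le e^{-\delta n/2}$ for large $n$. If $\mathcal A$ is nonempty, fixing one $y\in\mathcal A$ gives $\rho_n^{\otimes L}(\mathcal A)\le(CLe^{-\delta n/2})^L$. Summing over the choices of indices,
$$\rho_n^{\otimes n}(\mathcal B_n)\le n^L(CL)^Le^{-L\delta n/2}=O(e^{-(C_0+1)n}).$$

*Step 3: conclusion.* Almost surely, the conclusion of Step 1 holds for all $M$ and all rational $\varepsilon>0$. By Fubini, it is also almost surely true that, for a.e. $z$, all $M$ and all rational $\lambda<\lambda'$, only finitely many $\mathcal B_n$ occur. Fix such an outcome, with $\mu[P_n]\to\mu$.

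Let $Q_n\rightsquigarrow V$ along a subsequence. Take a nonexceptional $z$ and rationals with $V(z)<\lambda<\lambda'<\lambda''$. Pass to a subsequence with $f_n^\pm\rightsquigarrow v_\pm$, and put $\sigma=(\Delta m_{\lambda''})^-$ on $X$.

Fix $M$ and $\varepsilon$, and take $Y_n$ from Step 1. By Lemma 6(b), the first condition defining $\mathcal B_n$ holds for large $n$, so the second fails. By (10), the points of $Y_n$ are $n^{-3}$-separated for large $n$. Lemma 6(a) now shows that after deleting at most $L$ points we have $Y_n\subset X$ and $|f_n^+|\le e^{n\lambda'}$ on $Y_n$.

Let $\nu$ be a subsequential limit of $\frac1n\sum_{y\in Y_n}\delta_y$. Since $O$ is open, $(\mu-\nu)(O)\le2\varepsilon$. Lemma 7 gives $\sigma(E_M\cap X)\le4\pi\varepsilon$. As $\varepsilon$ and $M$ are arbitrary, $\sigma$ vanishes on $\bigcup_ME_M$.

By Proposition 5, $\sigma\ll\mathcal H^1$, so (11) gives $\sigma=0$. By Lemma 6(c), $U(z)\le\lambda''$. Thus $U\le V$ a.e., and Lemma 2 gives $V=U$. This proves (1), and weak convergence follows as before. ∎

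## 6. Consequences

### 6.1. Proof of Theorem C

First let $\mu$ have a smooth density supported in $\{|x|\le R\}$. The phase $\Phi_z$ is smooth and tends to $+\infty$ at $z$ and at $\infty$, locally uniformly in $(z,t)\in\mathbb C\times(0,1)$. Nearly optimal contours therefore stay away from $z$ and $\infty$, and $U_t(z)$ is locally Lipschitz in $(z,t)$.

The number $U_t(z)$ is a critical value of $\Phi_z$. Otherwise the gradient flow would push a nearly optimal contour below the level $U_t(z)$.

Critical points satisfy $(w-z)\mathcal C(w)=t$. Since $(w-z)\mathcal C(w)\to1$ as $w\to\infty$, they are bounded for $(z,t)$ in a compact set, by a constant depending only on that set and $R$. It follows that
$$(w,t)\mapsto(w-t/\mathcal C(w),\,t)$$
is a proper smooth map from $\{\mathcal C\ne0\}\times(0,1)$ to $\mathbb C\times(0,1)$.

By Sard's theorem, near a.e. $(z,t)$ the critical points form finitely many smooth branches $w_j$. Their critical values $\phi_j$ satisfy
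$$\partial_t\phi_j=-\log|w_j-z|,\qquad|\nabla_z\phi_j|=t/|w_j-z|.$$
The derivatives of $U$ and $\phi_j$ agree a.e. on $\{U=\phi_j\}$. This proves the equation in the smooth case. It also gives an a.e. positive lower bound for $|\nabla U_t|$ on each compact set, depending only on that set and $R$.

For general $\mu$, use $U_t^\varepsilon\downarrow U_t$ from Section 4. Convergence of subharmonic functions in $L^1_{\rm loc}$ implies convergence of their gradients in $L^1_{\rm loc}$. The gradients are bounded in $L^1_{\rm loc}$ uniformly in $t$ and $\varepsilon$, being conjugates of Cauchy transforms of measures of mass at most one. Their moduli have a locally uniform positive lower bound, above which $\log$ is Lipschitz. Dominated convergence in $t$ completes the proof. ∎

### 6.2. Proof of Corollary D

**Part 1.** Since $\bar\partial\mathcal C=\pi\mu$, the measure $\mu$ has a bounded density $h$. So Theorem A applies, and $\mathcal C$ is bounded. By Brouwer's theorem, $T=\mathrm{id}+\tau\mathcal C$ is onto.

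If $T(w)=z$, then $w$ is a critical point of $\Phi_z$. As $\nabla u$ is $L$-Lipschitz and $L\le1/|\tau|$, the phase is concave on the line through $w$ with direction $\sqrt{-\tau}$ and convex on the perpendicular line through $w$. The first line is admissible, and every admissible contour meets the second. Hence
$$U(T(w))=\Phi_{T(w)}(w)=u(w)+\tfrac12\operatorname{Re}\big(\tau\,\mathcal C(w)^2\big).\tag{12}$$
If $|\tau|L<1$, then $T$ is bi-Lipschitz with Jacobian $J>0$ a.e. Formula (12) gives $2\partial U=(z-T^{-1}(z))/\tau$. Therefore
$$\frac{\Delta U}{2\pi}=-\frac{\bar\partial(T^{-1})}{\pi\tau}=\frac{\bar\partial T}{\pi\tau J}\circ T^{-1}=\frac hJ\circ T^{-1},$$
which is the density of $T_\#\mu$.

If $|\tau|L=1$, apply this at time $s\tau$ and let $s\uparrow1$. Every limit point of $(\mathrm{id}+s\tau\mathcal C)^{-1}(z)$ is a $T$-preimage of $z$. By (12), the potentials converge pointwise and locally boundedly, so $\mu^\tau=T_\#\mu$ again.

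**Part 2.** For $\mathcal E_0$ we have $\mathcal C(w)=\bar w$ in the unit disc and $\mathcal C(w)=1/w$ outside. This function is $1$-Lipschitz, so Part 1 applies. By (12), the potential of $\mathcal E_\tau$ at $a+\tau\bar a$, for $|a|<1$, is
$$\tfrac12|a|^2+\tfrac12\operatorname{Re}(\tau\bar a^2)+\text{const}.\tag{13}$$

**Part 3.** The GUE eigenvalues, in random order, have density $\frac1{n!}\det K_n(x_i,x_j)$, with $K_n$ the scaled Hermite kernel. Hadamard's inequality gives (2) with $C_0=1$ and $\rho_n=n^{-1}K_n(x,x)\,dx$. These one-point densities are uniformly bounded, as follows from Mehler's formula with parameter $1-1/n$. So Theorem B applies, with $\mu=\mathcal E_1$ and heat time $\tau-1$.

Write $w=x+iy$. Off $[-2,2]$ we have $\mathcal C(w)=(w-\sqrt{w^2-4})/2$, so $u_{xx}=-u_{yy}=\operatorname{Re}\mathcal C'\le\frac12$. On $[-2,2]$,
$$u=x^2/4+\text{const},\qquad u_y(x\pm i0)=\pm\sqrt{1-x^2/4},$$
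and $u|_{\mathbb R}$ is $C^1$. Since $\operatorname{Re}\frac1{\tau-1}<-\frac12$, the real line is admissible, and $\Phi_z$ is concave on it and convex on vertical lines.

Let $z=a+\tau\bar a$ with $|a|<1$, and let $w_0=a+\bar a$. Then $(w_0-z)/(\tau-1)=-\bar a$. At $w_0$, the horizontal derivative of $\Phi_z$ vanishes. The one-sided vertical derivatives are $\pm\sqrt{1-(\operatorname{Re}a)^2}-\operatorname{Im}a$, and they have opposite signs.

So $w_0$ maximizes $\Phi_z$ on $\mathbb R$ and minimizes it on a vertical line, which every admissible contour meets. Hence
$$U(z)=\Phi_z(w_0)=(\operatorname{Re}a)^2+\tfrac12\operatorname{Re}\big((\tau-1)\bar a^2\big)+\text{const},$$
which is (13). The limit measure thus agrees with $\mathcal E_\tau$ on the open ellipse, which carries all of its mass. ∎

### 6.3. Proof of Corollary E

By Brolin's theorem [Br], $\mu[q^{\circ j}]\to\omega$, and $\omega$ is the measure of maximal entropy of $q$. Its Hausdorff dimension $s$ is at most $1$ [Pr]. By Zdunik's theorem [Zd], $\omega$ is singular with respect to $\mathcal H^s$ unless $q$ is critically finite with parabolic orbifold. Among polynomials, these are exactly the excluded maps. So $\omega$ is carried by a set of zero length, and Theorem A applies. ∎

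### 6.4. Radial measures and sharpness

Let $\mu$ be rotationally invariant. Circles about $0$ of radius greater than $|z|$ are admissible, and every admissible curve meets the outward ray from $z$. Hence
$$U_t(z)=\inf_{r>|z|}\big[u(r)-t\log(r-|z|)\big].$$
A rectifiable curve meets all but countably many circles about $0$ in zero length. So $\mu$ has no rectifiable part exactly when it charges no circle $|w|=r>0$.

Suppose now that $\mu$ has compact support and that
$$b_1=\mu(|w|<r)<t<\mu(|w|\le r)=b_2$$
for some $r>0$. Then $U_t(0)=u(r)-t\log r$.

Take $P_n=(w^N-r^N)R_n$ with uniformly bounded zeros, where $N/n\to b_2-b_1$ and the zeros of $R_n$ account for the rest of $\mu$. The summands $r^NR_n$ and $w^NR_n$ have radial limit potentials equal to $u$ on $|w|=r$. Their slopes there, as functions of $\log|w|$, are $b_1$ and $b_2$.

Apply Cauchy's estimate to the first summand on a slightly larger circle, and to the second on a slightly smaller one. This gives $V(0)<U_t(0)$ for every subsequential limit $Q_n\rightsquigarrow V$.

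By Theorem B, $U_t$ also arises from a sequence with bounded zeros and limit $\mu$. The Gauss–Lucas theorem and a comparison of leading coefficients give $V-U_t\to0$ at $\infty$. Hence $\Delta V\ne\Delta U_t$, and universality fails at this $t$.

## References

[ANP] J. Angst, O. Nguyen, G. Poly, *Convergence of higher derivatives of random polynomials with independent roots*, arXiv:2601.01212.

[As] T. Assiotis, *On the heat flow conjecture for random matrices*, arXiv:2608.05185.

[AMTV] J. Azzam, M. Mourgoglou, X. Tolsa, A. Volberg, *On a two-phase problem for harmonic measure in general domains*, arXiv:1609.06133.

[Bi] C. J. Bishop, *A characterization of Poissonian domains*, Ark. Mat. 29 (1991), 1–24.

[BHS] R. Bøgvad, C. Hägg, B. Shapiro, *Rodrigues' descendants of a polynomial and Boutroux curves*, Constr. Approx. 59 (2024).

[Br] H. Brolin, *Invariant sets under iteration of rational functions*, Ark. Mat. 6 (1965).

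[Do] J. L. Doob, *Classical Potential Theory and Its Probabilistic Counterpart*, Springer, 1984.

[EFS] A. Eremenko, B. Fuglede, M. Sodin, *On the Riesz charge of the lower envelope of δ-subharmonic functions*, Potential Anal. 1 (1992), 191–204.

[FY] R. Feng, D. Yao, *Zeros of repeated derivatives of random polynomials*, Anal. PDE 12 (2019).

[HS] C. Hägg, B. Shapiro, *The full shadow of a polynomial I*, arXiv:2610.09602.

[HH] B. C. Hall, C.-W. Ho, *The heat flow conjecture for polynomials and random matrices*, arXiv:2202.09660.

[HHJK] B. C. Hall, C.-W. Ho, J. Jalowy, Z. Kabluchko, *Zeros of random polynomials undergoing the heat flow*, Electron. J. Probab. 30 (2025).

[HP] B. C. Hall, D. Perales, *Repeated differentiation of deterministic polynomials with asymptotically radial root distributions*, arXiv:2607.16954.

[HPU] C. Henriksen, C. L. Petersen, E. Uhre, *Zero distributions of derivatives of polynomial families centering on a set*, arXiv:2312.14519.

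[HJK] A. Höfert, J. Jalowy, Z. Kabluchko, *Zeros of polynomial powers under the heat flow*, arXiv:2512.17808.

[Hö] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994.

[HK] J. Hoskins, Z. Kabluchko, *Dynamics of zeroes under repeated differentiation*, Exp. Math. 32 (2023).

[Ja] J. Jalowy, *Heat flow and repeated differentiation of polynomials with i.i.d. roots*, arXiv:2609.24867.

[Ka] Z. Kabluchko, *Critical points of random polynomials with independent identically distributed roots*, Proc. Amer. Math. Soc. 143 (2015).

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.

[NV] J. Najnudel, T. Vu, *Root dynamics of differentiated polynomials with rotationally invariant structure*, arXiv:2607.05054.

[OR] S. O'Rourke, *Repeated differentiation of random polynomials with i.i.d. rotationally invariant roots*, arXiv:2609.23909.

[OS] S. O'Rourke, S. Steinerberger, *A nonlocal transport equation modeling complex roots of polynomials under differentiation*, Proc. Amer. Math. Soc. 149 (2021).

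[Pr] F. Przytycki, *Hausdorff dimension of harmonic measure on the boundary of an attractive basin for a holomorphic map*, Invent. Math. 80 (1985).

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge, 1995.

[TV] T. Tao, V. Vu, *Random matrices: universality of ESDs and the circular law*, Ann. Probab. 38 (2010).

[To] V. Totik, *Distribution of critical points of polynomials*, Trans. Amer. Math. Soc. 372 (2019).

[Zd] A. Zdunik, *Parabolic orbifolds and the dimension of the maximal measure for rational maps*, Invent. Math. 99 (1990).

[Zh] H. Zhu, *Convergence for small-order derivatives of random polynomials with independent roots*, arXiv:2609.15984.
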